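\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\bmo}{\operatorname{bmo}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title{The sharp $A_2$ exponent for bi-parameter singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

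\begin{document}
\allowdisplaybreaks

\begin{abstract}
We show that the norm of the double Hilbert transform on $L^2(w)$ can be as large as $[w]_{A_2}^{5/4}$ and, up to a logarithmic factor, no larger. The upper bound holds for all tensor products of Calder\'on--Zygmund operators and for all paraproduct free bi-parameter operators. We also obtain the sharp exponent $9/4$ for commutators with little BMO functions, and new upper and lower bounds for bi-commutators.
\end{abstract}

\maketitle

\section{Introduction}
This paper determines how fast the weighted norm of a bi-parameter singular integral can grow with the $A_2$ constant of the weight. In one parameter the answer is the $A_2$ theorem
\begin{equation}\label{eq:A2}
\|T\|_{L^2(w)\to L^2(w)}\lesssim [w]_{A_2},
\end{equation}
due to Petermichl \cite{Pe} for the Hilbert transform $H$ and to Hyt\"onen \cite{Hy} for every Calder\'on--Zygmund operator (CZO). For the commutators $[b,T]$, $b\in\BMO$, the sharp exponent is $2$, see Chung--Pereyra--P\'erez \cite{CPP}.

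On a product space $\R^d=\R^{d_1}\times\R^{d_2}$ the relevant constant is
$$
[w]_{A_2}:=\sup_R\,\ave{w}_R\ave{w^{-1}}_R,
$$
where $\ave{w}_R$ is the average over a rectangle $R$, a product of two cubes. Weighted estimates in this setting go back to Fefferman--Stein \cite{FS}. Applying \eqref{eq:A2} in each variable bounds a tensor product $T_1\otimes T_2$ by $[w]_{A_2}^2$, and tensor product weights show that the exponent cannot be less than $1$. As far as we know, neither number has been improved in the literature, even for the double Hilbert transform $H_1H_2=H\otimes H$.

The usual tool for such questions is sparse domination. Its absence is a recurring obstacle in the bi-parameter theory, and Airta--Hyt\"onen--Li--Martikainen--Oikari \cite{AHLMO} meet a version of it in their study of the bi-commutators $[T_1,[b,T_2]]$. Barron--Conde-Alonso--Ou--Rey \cite{BCOR}, who give the sharp weighted bound as a motivation, disproved the $(1,1)$ sparse bound for the strong maximal operator, and Hu \cite{Hu} did the same for $H_1H_2$. A weaker domination involving square functions is due to Barron--Pipher \cite{BP}. For the strong maximal operator, Lerner \cite{Le} recently showed that the linear $A_2$ bound fails, while Ombrosi--Rey \cite{OR} improved the known upper bounds.

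For singular integrals the true exponent turns out to be neither $1$ nor $2$.

\begin{thm}\label{thm:main}
Let $T$ be a tensor product of two CZOs, or a paraproduct free bi-parameter CZO, on $\R^{d_1}\times\R^{d_2}$. Then, with an absolute constant $C$,
$$
\|T\|_{L^2(w)\to L^2(w)}\lesssim [w]_{A_2}^{5/4}\log^C(e[w]_{A_2}).
$$
Conversely, there are weights on $\R\times\R$ with $[w]_{A_2}$ arbitrarily large and
$$
\|H_1H_2\|_{L^2(w)\to L^2(w)}\gtrsim [w]_{A_2}^{5/4}.
$$
\end{thm}

The table collects the exponents of $[w]_{A_2}$ from Theorem \ref{thm:main} and from its commutator version, Theorem \ref{thm:comm}. Logarithmic factors are ignored.
\begin{center}
\begin{tabular}{ l | c | c | c }
 & by iteration & upper bound & lower bound \\ \hline
$H_1H_2$ & $2$ & $5/4$ & $5/4$ \\ \hline
$[b,H_1H_2]$, $b\in\bmo$ & $3$ & $9/4$ & $9/4$ \\ \hline
$[H_1,[b,H_2]]$, $b\in\BMO_{\rm prod}$ & $4$ & $5/2$ & $9/4$
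\end{tabular}
\end{center}
We do not close the gap on the last row, and we do not know whether the logarithm is needed. Bi-parameter CZOs with paraproducts that are not of tensor form are not covered.

We describe the method. Write $A=[w]_{A_2}$ and $\sigma=w^{-1}$. The upper bound reduces to inequalities $\int\phi^2\sigma\le N_\sigma\int(S\phi)^2\sigma$ between a Haar sum $\phi$ and its square function, together with their counterparts for $w$. The resulting operator bound is $(AN_\sigma N_w)^{1/2}$. We expand $\phi^2$, in the spirit of Cotlar's identity, and control the terms with a Carleson estimate for the Haar coefficients of $\sigma$ that costs one power of $A$ instead of two. This gives $N_\sigma\le A$, up to logarithms. The same expansion gives $N_\sigma\le A^{1/2}$ if the averages of $\sigma$ have not grown on the way to the rectangles of the sum. In a given direction the averages of $\sigma$ and $w$ cannot both grow, and this leads to $N_\sigma N_w\le A^{3/2}$.

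The Carleson estimate is a bi-parameter form of Buckley's summation condition \cite{Bu2}. Its proof uses a weighted variant of Merryfield's lemma \cite{Me}. Earlier two-parameter square function inequalities with general weights are due to Wilson \cite{Wi}. The building block of our example is a low-discrepancy measure, as in \cite{BCOR}, and we pass from a discrete model to the plane with the rapid oscillations of Bourgain \cite{Bo} and the remodelling of Nazarov \cite{Na}. See also \cite{DP,KT}.

Section \ref{sec:prelim} reduces the upper bound to dyadic forms. Section \ref{sec:carl} contains the Carleson estimates and Section \ref{sec:sq} the expansion of squares. The two halves of Theorem \ref{thm:main} are proved in Sections \ref{sec:lower} and \ref{sec:upper}, the first of which can be read on its own. Commutators are treated in Section \ref{sec:comm}.

\section{Preliminaries}\label{sec:prelim}

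\subsection{Basic notation}
The constants $C$, and those implied by $\lesssim$ and $\sim$, may depend on the dimensions and on the CZOs, but never on the weight. Points of $\R^d$ are written as $(x,y)$ and rectangles as $I\times J$. Averages in one variable are denoted by $\ave{f}_{I,1}$ and $\ave{f}_{J,2}$, and $\|f\|_\sigma$ is the $L^2(\sigma)$ norm.

In Sections \ref{sec:carl}, \ref{sec:sq} and \ref{sec:upper} all cubes come from fixed dyadic grids $\calD^1$, $\calD^2$. The $i$th ancestor of $I$ is $I^{(i)}$, and $R^{(i)}=I^{(i_1)}\times J^{(i_2)}$ for $R=I\times J$ and $i=(i_1,i_2)$. We write $\Delta_I$ for the martingale difference on $I$ and $M$ for the dyadic strong maximal operator. A superscript on a one-parameter operator indicates the variable in which it acts.

\subsection{Weights}
Throughout, $A=[w]_{A_2}$ and $\sigma=w^{-1}$, and statements about $\sigma$ apply equally to $w$. Almost every slice $\sigma(x,\cdot)$, $\sigma(\cdot,y)$ has $A_2$ constant at most $A$. By the Cauchy--Schwarz inequality,
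\begin{equation}\label{eq:fair}
\sigma(E)\ge A^{-1}\big(|E|/|R|\big)^2\sigma(R),\qquad E\subset R,
\end{equation}
and the same holds on slices. Iterating the one-parameter results \cite{Bu1,HPR} gives
\begin{equation}\label{eq:RH}
\|Mf\|_\sigma\lesssim A^2\|f\|_\sigma,\qquad \ave{\sigma^t}_R\lesssim\ave{\sigma}_R^t\quad\text{for } t=1+(CA)^{-1}.
\end{equation}
In particular, Rubio de Francia extrapolation preserves polynomial dependence on the weight constant. For $M_\sigma f=\sup_R 1_R\,\sigma(R)^{-1}\int_R|f|\sigma$ we have
\begin{equation}\label{eq:Msigma}
\|M_\sigma f\|_\sigma\lesssim A^C\|f\|_\sigma.
\end{equation}
Indeed, let $q=(2t)'$, so that $2-q\sim A^{-1}$. H\"older's inequality, \eqref{eq:RH} and $\ave{\sigma}_R^{-1/2}\le\ave{w^{1/2}}_R$ give $M_\sigma f\lesssim M\big(w^{1/2}(M|f\sigma^{1/2}|^q)^{1/q}\big)$.

\subsection{Singular integrals and model forms}
A \emph{system} is a family of operators $(D_I)$, indexed by a dyadic grid, of one of two kinds. Either $D_I=\Delta_I$ for all $I$, or
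$$
D_If=\mu_I^{1/2}\ave{f}_I1_I,\qquad\text{where }\sum_{I\subset I_0}\mu_I|I|\le|I_0|\text{ for all }I_0.
$$
In the first case we set $\mu_I=0$. In both cases $D_I$ is self-adjoint and has norm at most $2$ on every $L^p$, and $D_If$ is supported on $I$ and constant on its children. By orthogonality or the Carleson embedding theorem,
\begin{equation}\label{eq:bessel}
\Big\|\sum_I D_Ih_I\Big\|_2^2\le4\sum_I\|h_I\|_2^2 .
\end{equation}
Given a system in each variable, put $D_{I\times J}=D^1_ID^2_J$. Let $D'_R$ be built from another pair of systems, let $i,i'\in\{0,\dots,k\}^2$, and define
$$
\Lambda(f,g)=\sum_{K\in\calD^1\times\calD^2}\frac1{|K|}\sum_{R^{(i)}=K}\|D_Rf\|_1\sum_{R^{(i')}=K}\|D'_Rg\|_1.
$$
We set $L=2+k+\log A$, and write $X\lessapprox Y$ if $X\lesssim L^CY$ with $C$ absolute.

\begin{thm}\label{thm:dyadic}
We have $\Lambda(f,g)\lessapprox A^{5/4}\|f\|_w\|g\|_\sigma$.
\end{thm}

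This implies the upper bound of Theorem \ref{thm:main}. By \cite{Hy,Hy2}, a CZO with a standard kernel is an average over dyadic grids of a paraproduct, an adjoint paraproduct and a series of cancellative shifts, whose coefficients decay exponentially in the complexity. A tensor product of two such model operators is dominated by a form $\Lambda$, with $k$ the larger complexity. A bi-parameter CZO is \emph{paraproduct free} if Martikainen's representation \cite{Ma} of it contains only cancellative bi-parameter shifts. These are dominated by forms $\Lambda$ too, and again have exponentially decaying coefficients.

When proving Theorem \ref{thm:dyadic} we may assume that all functions are real, that the sum over $K$ is finite and, by truncation, that $w$ and $\sigma$ are bounded.

\section{Carleson estimates for weights}\label{sec:carl}

\subsection{One-parameter estimates}
Fix a system $(D_I)$ in one variable.

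\begin{lem}\label{lem:drift}
Let $v$ be a weight, $a,\lambda\ge1$, and let $\calF$ be a finite family of cubes such that
\begin{equation}\label{eq:length}
v\Big(\bigcup\big\{I'\in\calF\colon I'\subset I,\ \ave{v}_{I'}>e^\lambda\ave{v}_I\big\}\Big)\le\Big(1-\frac1a\Big)v(I),\qquad I\in\calF.
\end{equation}
Fix $0\le i\le k$, and let $h_Q\in L^\infty(Q;\ell^\infty_n)$ be given whenever $Q^{(i)}\in\calF$. Then
$$
\int\sup_{r>0}\Big|\sum_{|Q|>r}D_Qh_Q\Big|_{\ell^\infty_n}^2\,v\lesssim\big(a(\lambda+k)+\log n\big)\sum_Q\|h_Q\|_\infty^2v(Q).
$$
\end{lem}

\begin{proof}
Let $m_Q$ be the $v$-average of $D_Qh_Q$ over $Q$. The functions $D_Qh_Q-m_Q1_Q$ are martingale differences with respect to $v$. The space $\ell_n^\infty$ is uniformly isomorphic to $\ell_n^q$, $q=2+\log n$, which has martingale type $2$ with constant $\sqrt{q-1}$. By Doob's inequality these differences contribute the term with $\log n$.

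Next, $|m_Q|\le\alpha_Q\|h_Q\|_\infty$, where $\alpha_Q=\|D_Qv\|_1/v(Q)\le2$. By the dual form of the Carleson embedding theorem it is enough to show that
\begin{equation}\label{eq:car1}
\sum_{Q\subset Q_0,\ Q^{(i)}\in\calF}\alpha_Q^2v(Q)\lesssim a(\lambda+k)v(Q_0)
\end{equation}
for every cube $Q_0$. For any cube $S$ and $\rho\ge1$ we have
\begin{equation}\label{eq:range}
\sum_{Q\subset S,\ \ave{v}_Q\le e^\rho\ave{v}_S}\alpha_Q^2v(Q)\lesssim\rho\, v(S).
\end{equation}
If $D_Q=\Delta_Q$, let $\gamma=1-1/(2\rho)$. By Taylor's formula, $|Q|\ave{v}_Q^\gamma$ exceeds the sum of the same quantity over the children by at least a constant times $\rho^{-1}\alpha_Q^2|Q|\ave{v}_Q^\gamma$. Telescoping and using $\ave{v}_Q^{1-\gamma}\lesssim\ave{v}_S^{1-\gamma}$ gives \eqref{eq:range}. For the other kind of system $\alpha_Q^2=\mu_Q$, and the sum is at most $\int_S\min(\sup_{Q\subset S}1_Q\ave{v}_Q,e^\rho\ave{v}_S)\le(1+\rho)v(S)$.

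In \eqref{eq:car1} the cubes with $Q^{(i)}\not\subset Q_0$ contribute at most $4kv(Q_0)$. For the rest, start from the maximal cubes of $\calF$ inside $Q_0$, and let the stopping children of $I$ be the maximal cubes in the union \eqref{eq:length}. The stopping cubes satisfy $\sum v(S)\le av(Q_0)$, and each remaining $Q$ lies in a stopping cube $S$ with $\ave{v}_Q\le2^{kd}e^\lambda\ave{v}_S$. Now apply \eqref{eq:range}.
\end{proof}

The next lemma moves a difference from one function onto a cut-off. What matters is that it can be applied to its own right hand side in a second variable. Set $\theta=(1-1/L)^2$.

\begin{lem}\label{lem:exchange}
Let $h,v,v^{-1}\in L^\infty$, $v>0$, $u\in L^2\cap L^\infty$ and $0\le\zeta\le1$. Let $B_I=\sum_{I'}\ave{h}_{I'}^2\ave{v}_{I'}^{-\theta}$, where $I'$ runs over $I$ and its children. Then
$$
\sum_I\frac{\|D_Ih\|_2^2}{\ave{v}_I^\theta}\ave{u}_I^2\ave{\zeta}_I^4
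\lessapprox\int\frac{h^2}{v^\theta}u^2\zeta^4+\sum_IB_I\Big(\ave{\zeta}_I^4\|\Delta_Iu\|_2^2+\ave{u}_I^2\ave{\zeta}_I^2\|\Delta_I\zeta\|_2^2\Big).
$$
\end{lem}

\begin{proof}
Let $E_n$ be the conditional expectation on the cubes of side length $2^{-n}$. Write $h_n=E_nh$, and likewise for $v,u,\zeta$, and write $dX=X_{n+1}-X_n$. Below, $I$ is a cube of generation $n$. Put $\epsilon=1/L$, $\gamma=1-\epsilon$ and
$$
m_n=E_n\sum_{|Q|\le|I|}\mu_Q1_Q\in[0,1],\qquad V_n=v_n^\gamma(1+m_n)^\epsilon.
$$
Then $V_{n+1}\lesssim V_n$, and $E_nV_{n+1}\le(1-\epsilon\mu_I/2)V_n$ on $I$ by H\"older's inequality. Let $\Psi(s,t)=s^2t^{-\gamma}$, $Y_n=\Psi(h_n,V_n)\sim h_n^2v_n^{-\theta}$ and $P_n=E_nY_{n+1}-Y_n$. The Hessian form of $\Psi$ is at least $\epsilon t^{-\gamma}\ud s^2$, so Taylor's formula gives
\begin{equation}\label{eq:P1}
\int_IP_n\gtrsim\epsilon\ave{v}_I^{-\theta}\big(\mu_I\ave{h}_I^2|I|+\|\Delta_Ih\|_2^2\big)\ge\epsilon\ave{v}_I^{-\theta}\|D_Ih\|_2^2.
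\end{equation}
With $q=1+\epsilon$, the function $\Psi^{1/q}=|s|^{2/q}t^{1-2/q}$ is convex and decreasing in $t$, so $Y_n^{1/q}$ is a submartingale. The arithmetic-geometric mean inequality gives $r^q-1-q(r-1)\ge\epsilon(r^{q/2}-1)^2$ for $r\ge0$. Hence
\begin{equation}\label{eq:P2}
P_n\ge\epsilon E_n\big(Y_{n+1}^{1/2}-Y_n^{1/2}\big)^2.
\end{equation}

Let $U_n=u_n\zeta_n^2$ and $\rho=\zeta_n^2|du|+|u_n|\zeta_n|d\zeta|$. As $\zeta_{n+1}\lesssim\zeta_n$, we have $|dU|\lesssim\rho$. From $E_ndU=E_n[(\zeta_{n+1}^2-\zeta_n^2)du]+u_nE_n(d\zeta)^2$ we get $|U_nE_ndU|\lesssim E_n\rho^2$. Therefore, on $I$,
\begin{align*}
E_n(Y_{n+1}U_{n+1}^2)-Y_nU_n^2&\ge P_nU_n^2+2U_nE_n(dY\,dU)+2Y_nU_nE_ndU\\
&\ge\tfrac12P_nU_n^2-C\epsilon^{-1}B_IE_n\rho^2,
\end{align*}
where we applied the Cauchy--Schwarz inequality and \eqref{eq:P2} to the middle term. Integrate, sum over $n$ and use \eqref{eq:P1}.
\end{proof}

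\subsection{Bi-parameter estimates}
For a rectangle $R$ let
$$
\beta_R=\|D_R\sigma\|_1^2/\sigma(R).
$$
The following estimate is linear in $A$, although $D_R$ acts in two variables. The rectangles need not be contained in $Z$, and we will use this.

\begin{prop}\label{prop:carl}
For every measurable set $Z$ we have
$$
\sum_{R\colon|R\cap Z|\ge|R|/4}\beta_R\lessapprox A\sigma(Z).
$$
\end{prop}

\begin{proof}
By Chebyshev's inequality, $(16A)^{-1}\le\sigma/\ave{\sigma}_R\le16$ outside one eighth of $R$. So for each $R$ in the sum there is a $j$ with $2^j\lesssim\ave{\sigma}_R$ such that $Z\cap\{2^j<\sigma\le2^{j+1}\}$ has density $\gtrsim1/L$ in $R$. By scaling, it suffices to prove
\begin{equation}\label{eq:onelevel}
\sum_R\|D_R\sigma\|_2^2\ave{\sigma}_R^{-\theta}\ave{\zeta}_R^6\lessapprox A|Z|,\qquad\zeta=1_Z,
\end{equation}
when $Z\subset\{1<\sigma\le2\}$ has finite measure. In this case $\ave{w}_R\ge\ave{\zeta}_R/2$, so $\ave{\sigma}_R\le2A/\ave{\zeta}_R$ and
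\begin{equation}\label{eq:oneA}
\ave{\sigma}_R^{2-\theta}\ave{\zeta}_R^2\lesssim A.
\end{equation}
The same holds for averages on slices, and pointwise.

Fix $J$ and $y\in J$, and use Lemma \ref{lem:exchange} in the first variable with $h=D_J^2\sigma(\cdot,y)$, $v=\ave{\sigma}_{J,2}$ and $u=\zeta=\ave{1_Z}_{J,2}$. This bounds the left side of \eqref{eq:onelevel} by
\begin{align*}
&\int\sum_J\frac{\|D_J\sigma(x,\cdot)\|_2^2}{\ave{\sigma(x,\cdot)}_J^\theta}\ave{\zeta(x,\cdot)}_J^6\ud x\\
&\qquad+\sum_I\sum_{I'}\int_I\sum_J\frac{\|D_J\ave{\sigma}_{I',1}\|_2^2}{\ave{\sigma}_{I'\times J}^\theta}\ave{\Delta^1_I\zeta(x,\cdot)}_J^2\ave{\zeta}_{I\times J}^4\ud x,
\end{align*}
where $I'$ runs over $I$ and its children. Apply Lemma \ref{lem:exchange} to both sums over $J$. Now $h=v$, so $B_J\lesssim\ave{v}_J^{2-\theta}$, and \eqref{eq:oneA} applies to every resulting term. We are left with $A$ times
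$$
\|\zeta\|_2^2+\sum_J\|\Delta_J^2\zeta\|_2^2+\sum_I\|\Delta_I^1\zeta\|_2^2+\sum_{I,J}\|\Delta_I^1\Delta_J^2\zeta\|_2^2+\sum_{I,J}\|\Delta_I\ave{\zeta}_{J,2}\|_2^2\|\Delta_J\ave{\zeta}_{I,1}\|_2^2 .
$$
The first four terms equal $|Z|$. By the unweighted Fefferman--Stein and square function inequalities, the last is at most
\[
\int\sum_I(M\Delta_I^1\zeta)^2\sum_J(M\Delta_J^2\zeta)^2\lesssim\|\zeta\|_4^4=|Z|.\qedhere
\]
\end{proof}

The two marginals of $\sigma$ on a rectangle cannot both be very concentrated. For $K=I\times J$ let $X_0=I$, and for $s\ge1$ let $X_s$ be the union of the cubes $I'\subset I$ with $\ave{\sigma}_{I'\times J}>2^{(d+1)s}\ave{\sigma}_K$. Let $\kappa_1(K)\ge1$ be the least $s$ with $\sigma(X_s\times J)\le\frac23\sigma(K)$. Define $Y_t\subset J$ and $\kappa_2(K)$ symmetrically.

\begin{lem}\label{lem:hyperbola}
We have $\kappa_1(K)\kappa_2(K)\le48A$.
\end{lem}

\begin{proof}
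If $s<\kappa_1(K)$ and $t<\kappa_2(K)$, then $\sigma(X_s\times Y_t)\ge\sigma(K)/3$. The set $X_{s+1}$ covers at most half of each maximal cube of $X_s$, and similarly for $Y_t$. By \eqref{eq:fair}, each of the disjoint sets $(X_s\setminus X_{s+1})\times(Y_t\setminus Y_{t+1})$ has $\sigma$-measure at least $\sigma(K)/(48A)$.
\end{proof}

Finally, choose a median $m_K$ of $\sigma$ on $K$, so that $1/m_K$ is a median of $w$. The numbers $a_\sigma(K)=\ave{\sigma}_K/m_K$ and $a_w(K)=\ave{w}_Km_K$ are at least $1/2$, and
\begin{equation}\label{eq:median}
a_\sigma(K)a_w(K)\le A.
\end{equation}

\section{Expansion of squares and corollaries}\label{sec:sq}
Let $\calK$ be a finite family of rectangles with coefficients $c_K>0$. Whenever $R^{(i)}=K\in\calK$, let $\eta_R$ be a function supported on $R$ and constant on its children, with $|\eta_R|\le c_K$. For $\calG\subset\calK$ put
$$
\phi_\calG=\sum_{R^{(i)}\in\calG}D_R\eta_R,\qquad\|c\|_\calG^2=\sum_{K\in\calG}c_K^2\sigma(K).
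$$
While $\calG$ is fixed we write $\phi=\phi_\calG$ and regard the other $\eta_R$ as zero. On an arbitrary rectangle $R=I\times J$ define
$$
\Phi_R=\sum_{I'\supsetneq I,\ J'\supsetneq J}D_{I'\times J'}\eta_{I'\times J'},\quad
\eta_R^1=\sum_{J'\supsetneq J}D_{J'}^2\eta_{I\times J'},\quad
\eta_R^2=\sum_{I'\supsetneq I}D_{I'}^1\eta_{I'\times J}.
$$
On $R$ these are a constant, a function of $x$ and a function of $y$, respectively. The partial square functions of $\phi$ are given by
$$
S_1(x,y)^2=\sum_{I\ni x}\sup_{J\ni y}\|\eta^1_{I\times J}\|_\infty^2,\qquad
S_2(x,y)^2=\sum_{J\ni y}\sup_{I\ni x}\|\eta^2_{I\times J}\|_\infty^2.
$$
Taking $h_J=\eta^2_{I\times J}$ for a sufficiently small $I\ni x$, we see that
\begin{equation}\label{eq:slice}
\phi(x,\cdot)=\sum_JD_Jh_J,\qquad\sum_J\|h_J\|_\infty^21_J\le S_2(x,\cdot)^2.
\end{equation}

\begin{lem}\label{lem:square}
Suppose that $|R\cap Z|\ge|R|/2$ whenever $R^{(i)}\in\calG$. Then
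\begin{align*}
\|\phi\|_\sigma^2\lessapprox\|S_1\|_\sigma^2+\|S_2\|_\sigma^2&+A^{1/2}\|S_2\|_\sigma\sum_{p\in\mathbb Z}2^p\sigma(\{S_1>2^p\})^{1/2}\\
&+A^{1/2}\|c\|_\calG\big(\|\phi1_Z\|_\sigma+\|S_1\|_\sigma+\|S_2\|_\sigma\big).
\end{align*}
\end{lem}

\begin{proof}
Expand $\phi^2$ as a sum over pairs of rectangles. By inclusion-exclusion and \eqref{eq:slice}, the pairs with a common side contribute at most $4(S_1^2+S_2^2)$. Any other intersecting pair is either nested or crossing. Grouping the pairs by their intersection $R$ gives
$$
\phi^2\le4(S_1^2+S_2^2)+2\sum_R\Phi_RD_R\eta_R+2\sum_RD_R(\eta_R^1\eta_R^2).
$$
We integrate against $\sigma$, using $|\int(D_Rh)\sigma|\le\|h\|_\infty(\beta_R\sigma(R))^{1/2}$.

We start with the crossing pairs. Let $\calR_p$ consist of the rectangles $I\times J$ with $4^p<\sum_{I'\supseteq I}\|\eta^1_{I'\times J}\|_\infty^2\le4^{p+1}$. They lie in $\{S_1>2^p\}$. Summing first over $I$ for fixed $J$ shows that
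$$
\sum_{R\in\calR_p}\|\eta^1_R\|_\infty^2\|\eta^2_R\|_\infty^21_R\le4^{p+1}S_2^2.
$$
By the Cauchy--Schwarz inequality and Proposition \ref{prop:carl}, the contribution of $\calR_p$ is $\lessapprox A^{1/2}\|S_2\|_\sigma2^p\sigma(\{S_1>2^p\})^{1/2}$.

The nested pairs contribute at most $2\|c\|_\calG(\sum_{R^{(i)}\in\calG}\Phi_R^2\beta_R)^{1/2}$. On such a rectangle $R=I\times J$ we have $\phi=\Phi_R+X+Y$, where
$$
X=\sum_{I'\subset I}D_{I'}\eta^1_{I'\times J},\qquad Y(x,\cdot)=\sum_{J'\subset J}D_{J'}h_{J'}.
$$
Let $\lambda=|\Phi_R|/3$. Keep in $X$ only those $I'$ with $\sum_{I'\subset I''\subset I}\|\eta^1_{I''\times J}\|_\infty^2\le(\lambda/8)^2$. This does not change $X$ where $S_1\le\lambda/8$, so \eqref{eq:bessel} gives
$$
|R\cap\{|X|>\lambda,\ S_1\le\lambda/8\}|\le|R|/16.
$$
The same holds for $Y$ and $S_2$. At the points of $R\cap Z$ outside these two sets, the function $W=|\phi|1_Z+S_1+S_2$ is at least $\lambda/8$. Thus $W\ge|\Phi_R|/24$ on a quarter of $R$. Proposition \ref{prop:carl}, applied to the level sets of $W$, yields
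\[
\sum_{R^{(i)}\in\calG}\Phi_R^2\beta_R=\int_0^\infty2t\sum_{R^{(i)}\in\calG,\ |\Phi_R|>t}\beta_R\ud t\lessapprox A\|W\|_\sigma^2.\qedhere
\]
\end{proof}

The partial square functions are controlled by one-parameter theory. Say that $\calG$ has \emph{length $\kappa$ in the first direction} if, for every $J$, the family $\{I\colon I\times J\in\calG\}$ satisfies \eqref{eq:length} with $v=\ave{\sigma}_{J,2}$ and $a\lambda\lesssim\kappa$. Then
\begin{equation}\label{eq:partial}
\|S_2\|_\sigma^2\lesssim(1+k)\kappa\|c\|_\calG^2.
\end{equation}
To see this, fix $J$ and view $h_Q=\sum_{(J')^{(i_2)}=J}\eta_{Q\times J'}$ as a function on $Q$ with values in the step functions on $J$, that is, in $\ell^\infty_n$ with $n\le2^{(k+1)d}$. Apply Lemma \ref{lem:drift}, multiply by $|J|$ and sum over $J$. Symmetrically, length in the second direction controls $S_1$.

\subsection{Atoms}
We localise in order to handle the sum over $p$ in Lemma \ref{lem:square}. Let $O_j=\{\sum_{\calK}c_K^21_K>4^j\}$. Let $\calK_j$ consist of those $K\in\calK$ for which $j$ is the largest integer with $\sigma(K\cap O_j)>\sigma(K)/2$. Put
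$$
\Omega_j=\bigcup_{K\in\calK_j}K,\qquad e_j=4^j\sigma(\Omega_j).
$$
If $\calG\subset\calK_j$, then $\phi$, $S_1$ and $S_2$ are supported in $\Omega_j$.

\begin{lem}\label{lem:apriori}
There is a constant $C_0$ such that $\sum_je_j\le e^{C_0L}\|c\|_\calK^2$ and, for all $\calG\subset\calK_j$,
$$
\big\||\phi|+S_1+S_2\big\|_{L^4(\sigma)}\le e^{C_0L}2^j\sigma(\Omega_j)^{1/4}.
$$
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:Msigma}. For $h\ge0$ we have
$$
\sum_{K\in\calK_j}c_K^2\int_Kh\sigma\le2\sum_{K\in\calK_j}c_K^2\int_{K\setminus O_{j+1}}(M_\sigma h)\sigma\lesssim4^j\int_{\Omega_j}(M_\sigma h)\sigma.
$$
By duality, the second claim therefore holds for $s=(\sum_{\calK_j}c_K^21_K)^{1/2}$ in place of $|\phi|+S_1+S_2$. If $v$ is any bi-parameter $A_2$ weight, its slices and partial averages satisfy \eqref{eq:length} for every family, with $\lambda=2$ and $a\sim[v]_{A_2}$, by \eqref{eq:fair}. So \eqref{eq:partial}, \eqref{eq:slice} and Lemma \ref{lem:drift} give $\||\phi|+S_1+S_2\|_v\lesssim(1+k)[v]_{A_2}\|s\|_v$. Extrapolate this to $L^4(\sigma)$.
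\end{proof}

We will allow errors of size $\epsilon_j:=e^{-(C_0+1)L}e_j$. They satisfy $\sum_j\epsilon_j\le A^{-1}\|c\|_\calK^2$.

\subsection{Flat rectangles}
Let $\delta=2^{-kd-2}$ and $\Gamma=e^{C_1L}$, where the constant $C_1$ is fixed below. For a set $\Omega$ write $\widetilde\Omega=\{M1_\Omega>\delta\}$, so that $\sigma(\widetilde\Omega)\le e^{CL}\sigma(\Omega)$. Let $U_2^\sigma(\Omega)$ be the set of points $(x,y)$ for which there are cubes with $y\in J'\subset J$, $\{x\}\times J\subset\Omega$ and
$$
\ave{\sigma}_{J',2}(x)>A\Gamma\ave{\sigma}_{J,2}(x).
$$
Define $V_2^\sigma(\Omega)$ in the same way with the condition $\ave{\sigma}_{J',2}(x)<\Gamma^{-1}\ave{\sigma}_{J,2}(x)$. The sets $U_1^\sigma$, $V_1^\sigma$ are defined symmetrically. Thus $U$ records a large rise of $\sigma$ inside $\Omega$, and $V$ a large drop. Drops are rare:
\begin{equation}\label{eq:drop}
\sigma(V_m^\sigma(\Omega))\le8A\Gamma^{-1}\sigma(\Omega),\qquad m=1,2.
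\end{equation}
Indeed, on a slice $v$ of $\sigma$, start from the maximal cubes in the slice of $\Omega$ and stop whenever the average doubles. By \eqref{eq:fair} the stopping cubes $S$ have total $v$-measure at most $4A$ times that of the slice of $\Omega$. Each $J'$ as above lies in some $S$ with $\ave{v}_{J'}<2\Gamma^{-1}\ave{v}_S$, and the union of such cubes has $v$-measure at most $2\Gamma^{-1}v(S)$.

\begin{defn}
A rectangle $K\in\calK_j$ is \emph{flat in direction $m$} if $|K\cap U_m^\sigma(\Omega_j)|\le2\delta|K|$. It is \emph{exceptional} if $|K\cap V_m^\sigma(\widetilde\Omega_j)|>\delta|K|$ for $m=1$ or $m=2$.
\end{defn}

\begin{prop}\label{prop:N}
Let $\calG\subset\calK$. The estimate
$$
\|\phi_\calG\|_\sigma^2\lessapprox N\|c\|_\calG^2+A^{-1}\|c\|_\calK^2
$$
holds with
\begin{enumerate}
\item $N=A$ in every case;
\item $N=A^{1/2}$ if all $K\in\calG$ are flat in both directions;
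\item $N=(aA)^{1/2}$ if all $K\in\calG$ are flat in the same direction and satisfy $a_\sigma(K)\le a$, where $1\le a\lesssim A$;
\item $N=1$ if all $K\in\calG$ are exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi_j=\phi_{\calG\cap\calK_j}$. For $j<j'$, H\"older's inequality and Lemma \ref{lem:apriori} give
$$
\int|\phi_j\phi_{j'}|\sigma\le e^{2C_0L}2^{(j-j')/2}e_j^{1/4}e_{j'}^{3/4}.
$$
For large $C$, the pairs with $j'-j>CL$ thus contribute at most $A^{-1}\|c\|_\calK^2$ to $\|\phi_\calG\|_\sigma^2$. The others contribute $\lesssim L\sum\|\phi_j\|_\sigma^2$. So we may assume that $\calG\subset\calK_j$, and it is enough to prove $\|\phi\|_\sigma^2\lessapprox N\|c\|_\calG^2+\epsilon_j$.

In case (4), $\phi$ is supported in the enlargement of $V_1^\sigma(\widetilde\Omega_j)\cup V_2^\sigma(\widetilde\Omega_j)$. By \eqref{eq:drop} this set has $\sigma$-measure at most $e^{CL}\Gamma^{-1}\sigma(\Omega_j)$. H\"older's inequality and Lemma \ref{lem:apriori} give $\|\phi\|_\sigma^2\le\epsilon_j$ once $C_1$ is large enough. This fixes $C_1$.

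In the other cases we use Lemma \ref{lem:square}. Each term of the sum over $p$ is at most
$$
\min\big(\|S_1\|_\sigma,\ 2^p\sigma(\Omega_j)^{1/2},\ 2^{-p}\|S_1\|_{L^4(\sigma)}^2\big)\le\min\big(\|S_1\|_\sigma,\ e^{2C_0L}2^{-|p-j|}e_j^{1/2}\big),
$$
and $\|S_2\|_\sigma\le e^{C_0L}e_j^{1/2}$. Splitting the sum at $|p-j|=CL$, we obtain
\begin{equation}\label{eq:square}
\begin{split}
\|\phi\|_\sigma^2\lessapprox\epsilon_j+\|S_1\|_\sigma^2+\|S_2\|_\sigma^2&+A^{1/2}\|S_1\|_\sigma\|S_2\|_\sigma\\
&+A^{1/2}\|c\|_\calG\big(\|\phi1_Z\|_\sigma+\|S_1\|_\sigma+\|S_2\|_\sigma\big).
\end{split}
\end{equation}

In case (1), split $\calG$ into $O(L)$ families on which $\kappa_1(K)\sim\kappa$, where $1\le\kappa\lesssim A$. By Lemma \ref{lem:hyperbola}, $\kappa_2(K)\lesssim A/\kappa$. Taking $a=3$ in \eqref{eq:length}, we see that such a family has lengths $\kappa$ and $A/\kappa$ in the two directions. Now \eqref{eq:partial} and \eqref{eq:square} with $Z=\R^d$ give
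$$
\|\phi\|_\sigma^2\lessapprox\epsilon_j+A\|c\|_\calG^2+A^{1/2}\|c\|_\calG\|\phi\|_\sigma,
$$
and the last term can be absorbed.

In cases (2) and (3), assume by symmetry that the rectangles are flat in the second direction, and let $Z$ be the complement of $U_2^\sigma(\Omega_j)$. By the choice of $\delta$, this set satisfies the hypothesis of Lemma \ref{lem:square}. We make three observations.

First, $\|\phi1_Z\|_\sigma\lessapprox\|S_2\|_\sigma$. Indeed, on $Z$ we may keep in \eqref{eq:slice} only the cubes $J$ for which $h_J\ne0$ and $\{x\}\times J$ meets $Z$. They satisfy $\{x\}\times J\subset\Omega_j$. By the definition of $Z$, the union in \eqref{eq:length} is empty for this family when $v=\sigma(x,\cdot)$ and $e^\lambda=A\Gamma$. So Lemma \ref{lem:drift} applies with $a=1$ and $\lambda\lesssim L$.

Second, flatness in a direction gives length $L$ in that direction. Let $K'=I\times J'\subset K=I\times J$ belong to $\calG$. For at least half of the points $x\in I$ we have $\ave{\sigma}_{J',2}(x)\le A\Gamma\ave{\sigma}_{J,2}(x)$. By Chebyshev's inequality, one of these points also satisfies $\ave{\sigma}_{J,2}(x)\le5\ave{\sigma}_K$ and $\ave{w}_{J',2}(x)\le5\ave{w}_{K'}$. Hence
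$$
\ave{\sigma}_{K'}\le A/\ave{w}_{K'}\le5A\ave{\sigma}_{J',2}(x)\le25A^2\Gamma\ave{\sigma}_K,
$$
and \eqref{eq:length} holds with $a=1$ and $\lambda\lesssim L$.

Third, the condition $a_\sigma(K)\le a$ gives length $a$. With $\lambda=2$, the union in \eqref{eq:length} covers less than a quarter of $K$. The rest of $K$ has $\sigma$-measure at least $m_K|K|/4\ge\sigma(K)/(4a)$.

By \eqref{eq:partial} we conclude that $\|S_1\|_\sigma\lessapprox\|c\|_\calG$ and $\|S_2\|_\sigma\lessapprox a^{1/2}\|c\|_\calG$, where $a=1$ in case (2). Now \eqref{eq:square} finishes the proof.
\end{proof}

\section{The lower bound}\label{sec:lower}
We build the weight from finitely many independent random signs, and then realise the signs as functions on the plane. A \emph{digit} is a pair $(c,s)$ of random signs. Each of the variables $x$, $y$ carries its own ordered list of digits. The model Hilbert transform $\calH$ acts on a product of signs through the last digit that occurs in it:
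$$
c\mapsto\lambda s,\qquad s\mapsto-\lambda c,\qquad cs\mapsto0,\qquad\calH1=0.
$$
Here $\lambda=8\pi^{-2}\sum_{l\ge0}(-1)^l(2l+1)^{-2}\in(0,1)$, so $\calH$ is an antisymmetric contraction on $L^2$. It is the conjugate function operator compressed to the functions of $c=\sgn\cos$ and $s=\sgn\sin$.

\subsection{The building block}
Let $n=2^m$ be large. A \emph{block} consists of $x$-digits $(c_r,s_r)$ in the order $r=1,\dots,n$, and $y$-digits $(c'_r,s'_r)$ in the reverse order $r=n,\dots,1$. Let $\varepsilon_r=c_rc'_r$. Revealing an initial segment of each list determines the $\varepsilon_r$ in an interval of indices, which we call the \emph{window}. The other $\varepsilon_r$ remain independent random signs. For intervals $W\subset[1,n]$ set
$$
\pi_W=\prod_{r\in W}(1+\varepsilon_r),\qquad\pi_W^*=\max_{W'\subset W}\pi_{W'},
$$
where $\pi_\emptyset=1$ and the maximum is over intervals. We omit the subscript when $W=[1,n]$.

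\begin{lem}\label{lem:G}
There is an event $G\subset\{\pi^*<16n\}$ such that $\E[1_G\calH_1\calH_2\pi]\gtrsim n$, and such that the conditional probability of $G$, given all the $x$-digits or all the $y$-digits, is a constant $p\in[1/3,1/2]$.
\end{lem}

\begin{proof}
A union bound over the intervals of length $m+4$ gives $\PP(\pi^*\ge16n)\le1/16$. Let $X$ be the number of intervals of length $m$ on which all $\varepsilon_r=1$. Then $1/2\le\E X\le1$ and $\E X^2\le(1+2\sum_{l\ge1}2^{-l}+\E X)\E X\le4\E X$. So $\PP(X>0)\ge1/8$, and $\PP(n\le\pi^*<16n)\ge1/16$.

We have $\pi=1+\sum_r\varepsilon_r+\sum_{r<t}\varepsilon_r\pi_{(r,t)}\varepsilon_t$. In the term $(r,t)$ the last $x$-digit has index $t$ and the last $y$-digit has index $r$. Hence
$$
h:=\calH_1\calH_2\pi=\lambda^2\sum_{r\le t}q_{rt}\,s'_rs_t,\qquad|q_{rt}|=\pi_{(r,t)},
$$
where $q_{rt}$ depends only on $c,c'$. It follows that $\E(|h|\mid c,c')\ge\lambda^2\max|q_{rt}|\ge\lambda^2\pi^*/4$. Let $G$ be the event that $\pi^*<16n$ and that either $h>0$, or $h=0$ and $s_1s'_1=1$. Changing the sign of every $s_r$, or of every $s'_r$, exchanges $G$ with its complement in $\{\pi^*<16n\}$. So both conditional probabilities equal $\frac12\PP(\pi^*<16n)$, and $\E1_Gh=\frac12\E1_{\{\pi^*<16n\}}|h|\gtrsim n$.
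\end{proof}

Define
$$
\sigma_0=1+\frac\pi n+\frac1{n^3}\sum_{W\ne\emptyset}\pi_W.
$$
If $\E_V$ is the conditional expectation given initial segments with window $V$, then $\E_V\pi_W=\pi_{W\cap V}$. Therefore
\begin{equation}\label{eq:sigma0}
\E_V\sigma_0\le1+2\pi_V^*/n,\qquad\sigma_0\ge\max(1,\pi_V^*/n^3),\qquad\E_V\sigma_0\,\E_V\sigma_0^{-1}\le3n^2.
\end{equation}

\subsection{The weight}
Let $N=n^2$, and take $N$ consecutive blocks, numbered $0,\dots,N-1$. A superscript $(l)$ denotes a function evaluated on block $l$. Let $\tau$ be the number of the first block for which $G$ fails, with $\tau=N$ if there is none. Define $w=\sigma^{-1}$ by
$$
\sigma=p^l\sigma_0^{(l)}\ \text{ on }\{\tau=l\},\ l<N,\qquad\sigma=p^N/N\ \text{ on }\{\tau=N\}.
$$

\begin{lem}\label{lem:model}
Let $\E'$ be the conditional expectation given an initial segment of the $x$-digits and an initial segment of the $y$-digits. Then $\E'w\,\E'\sigma\lesssim n^2$ and $\inf_t\E'|\tau-t|\lesssim1$.
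\end{lem}

\begin{proof}
Suppose that the $x$-segment is the shorter one, the other case being symmetric. Let $l$ be the first block that it does not contain completely. If there is no such block, or if $\tau<l$, then $\tau$ and $w$ are already determined. Otherwise condition further on all the $y$-digits and on all of block $l$. The later blocks remain independent, and in each of them $G$ has probability $p$ and $\sigma_0$ has mean at most $3$. Thus $\tau\ge l'$ has conditional probability $1_G^{(l)}p^{l'-l-1}$ for $l'>l$. This gives $\E'|\tau-l|\lesssim1$ and
$$
\E'\sigma\lesssim p^l\E'\sigma_0^{(l)},\qquad\E'w\lesssim p^{-l}\big(\E'(1/\sigma_0^{(l)})+N\E'1_G^{(l)}\big).
$$
Let $V$ be the window in block $l$. If $\pi_V^*\ge16n$, then $\E'1_G^{(l)}=0$. If not, then $\E'\sigma_0^{(l)}\le33$. In both cases the claim follows from \eqref{eq:sigma0}.
\end{proof}

We also have $\E w\ge N$ and $\E\sigma\ge1/2$. Let $\psi=\pi-\pi_{[1,m+4]}$. This function is supported in $\{\pi^*\ge16n\}$, and $\E\psi^2/\sigma_0\lesssim n$. Since $\|\pi_{[1,m+4]}\|_2=4\sqrt n$, Lemma \ref{lem:G} gives $\E1_G\calH_1\calH_2\psi\gtrsim n$. Our test functions are
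$$
f=\sum_{l<N}f_l,\quad f_l=1_{\{\tau\ge l\}}\psi^{(l)},\qquad g=p^{-N}1_{\{\tau=N\}}.
$$
The function $f_l$ is supported in $\{\tau=l\}$, so
\begin{equation}\label{eq:norms}
\E f^2w\lesssim Nn,\qquad\E g^2\sigma=1/N.
\end{equation}
Each monomial of $\psi$ contains both an $x$-digit and a $y$-digit. So $\calH_1$ and $\calH_2$ act only on the factor $\psi^{(l)}$ of $f_l$, and by independence of the blocks
\begin{equation}\label{eq:pairing}
\E[g\,\calH_1\calH_2f_l]=p^{-1}\E[1_G\calH_1\calH_2\psi]\gtrsim n.
\end{equation}

\subsection{Transference to the plane}
We realise the $j$th digit as a $1$-periodic function on $\R$, depending on positive integers $\nu_1,\dots,\nu_j$. Let $\mathcal P_0$ consist of the unit intervals. Cut each $Q\in\mathcal P_{j-1}$ into Whitney intervals at the points whose distance from an endpoint is $2^{-l}|Q|$, $l\ge1$. On a Whitney interval $W$ the $j$th digit is
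$$
(\sgn\cos\vartheta,\ \sgn\sin\vartheta),\qquad\vartheta=2\pi\nu_j(x-\inf W)/|W|,
$$
and $\mathcal P_j$ consists of the quarter periods. On each such $W$, the digits of index at least $j$ are independent and uniformly distributed. We use this construction in both variables, and restrict $f$ and $g$ to $[0,1]^2$.

Given any interval $I$, let $j$ be the largest index for which $I$ lies in an element of $\mathcal P_j$, with $j=0$ if there is none. The first $j$ digits are constant on $I$. If $Q\in\mathcal P_{j+1}$ meets $I$, then $I\cap Q$ shares an endpoint with $Q$, so it is covered by Whitney intervals of $Q$ of total length at most $2|I\cap Q|$. As digit $j+1$ takes four values, the distribution on $I$ of the digits after the $j$th is at most $8$ times the uniform one. Hence the average of a non-negative function of the digits over an arbitrary rectangle is at most $64$ times a conditional expectation $\E'$. By Lemma \ref{lem:model}, uniformly in the $\nu_j$,
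\begin{equation}\label{eq:real}
[w]_{A_2}\sim n^2,\qquad\|\tau\|_{\bmo}:=\sup_R\ave{|\tau-\ave{\tau}_R|}_R\lesssim1.
\end{equation}

Let $\nu_{nN},\dots,\nu_1$ tend to infinity, in this order. For functions $u,u'$ of the digits in one variable, restricted to $[0,1]$, we claim that
\begin{equation}\label{eq:limit}
\langle Hu,u'\rangle\to\E[u'\calH u].
\end{equation}
It suffices to consider monomials, not both constant. Let $j$ be the last digit occurring in $u$ or $u'$. If it occurs in only one of them, that one tends weakly to zero as $\nu_j\to\infty$. If it occurs in both, expand it in a Fourier series in $\vartheta$ on each Whitney interval and use $\|(H+i\sgn\xi)(1_We^{i\xi x})\|_2\to0$ as $|\xi|\to\infty$. Thus $H$ acts in the limit as the conjugate function operator in $\vartheta$, which gives \eqref{eq:limit}.

By \eqref{eq:norms}, \eqref{eq:pairing} and \eqref{eq:limit}, for suitable $\nu_j$ we have
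$$
\|H_1H_2\|_{L^2(w)\to L^2(w)}\ge\frac{\langle H_1H_2f,g\rangle}{\|f\|_w\|g\|_\sigma}\gtrsim\frac{Nn}{\sqrt n}=n^{5/2}\sim[w]_{A_2}^{5/4}.
$$
This is the lower bound of Theorem \ref{thm:main}.

\section{The upper bound}\label{sec:upper}
We return to the form $\Lambda(f,g)$ and a general weight. Put
$$
c_K=\frac1{\sigma(K)}\sum_{R^{(i)}=K}\|D_Rf\|_1,\qquad c'_K=\frac1{w(K)}\sum_{R^{(i')}=K}\|D'_Rg\|_1,
$$
and let $\calK$ be the finite family of rectangles in the sum with $c_Kc'_K\ne0$. We apply Section \ref{sec:sq} twice: to $\sigma$ with $\eta_R=c_K\sgn D_Rf$, and to $w$ with $\eta_R=c'_K\sgn D'_Rg$. A rectangle can thus be flat or exceptional for either weight. The norms $\|c'\|_\calG$ are formed with $w$.

\begin{lem}\label{lem:dichotomy}
If $K\in\calK$ is exceptional for neither weight, then in each direction it is flat for at least one of them.
\end{lem}

\begin{proof}
Consider the second direction. Let $\Omega$ and $\Omega'$ be the sets $\Omega_j$ attached to $K=I\times J$ in the constructions for $\sigma$ and $w$. Both are bounded and contain $K$. Let $J_\sigma\supset J$ be the largest cube with
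$$
|\{x\in I\colon\{x\}\times J_\sigma\subset\Omega\}|>\delta|I|,
$$
and define $J_w$ from $\Omega'$ in the same way. By symmetry assume that $J_\sigma\subset J_w$. Note that $I\times J_w\subset\widetilde{\Omega'}$.

For $x\in I$ outside a set of measure $\delta|I|$, every cube $Q$ that meets $J$ and satisfies $\{x\}\times Q\subset\Omega$ lies in $J_\sigma$. Then $\{x\}\times Q\subset\widetilde{\Omega'}$. By the $A_2$ condition on the slice, $\ave{\sigma}_{Q',2}(x)>A\Gamma\ave{\sigma}_{Q,2}(x)$ implies $\ave{w}_{Q',2}(x)<\Gamma^{-1}\ave{w}_{Q,2}(x)$. Therefore
\[
|K\cap U_2^\sigma(\Omega)|\le\delta|K|+|K\cap V_2^w(\widetilde{\Omega'})|\le2\delta|K|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
For $\calG\subset\calK$ we have $\|c\|_\calG^2=\langle f,\phi_\calG\rangle\le\|f\|_w\|\phi_\calG\|_\sigma$. Case (1) of Proposition \ref{prop:N} with $\calG=\calK$ gives $\|c\|_\calK^2\lessapprox A\|f\|_w^2$. Inserting this in the error term, we get $\|c\|_\calG^2\lessapprox N\|f\|_w^2$ in each case of that proposition. The same holds for $c'$ and $g$. So if the values $N_\sigma$ and $N_w$ are available for $\calG$, its contribution to $\Lambda(f,g)$ is
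$$
\sum_{K\in\calG}c_Kc'_K\frac{\sigma(K)w(K)}{|K|}\le A^{1/2}\|c\|_\calG\|c'\|_\calG\lessapprox(AN_\sigma N_w)^{1/2}\|f\|_w\|g\|_\sigma.
$$
It remains to cover $\calK$ by $O(L)$ families with $N_\sigma N_w\lesssim A^{3/2}$.

The rectangles that are exceptional for a given weight have $N_\sigma N_w=A$. Those that are flat in both directions for a given weight have $N_\sigma N_w=A^{3/2}$. By Lemma \ref{lem:dichotomy}, each remaining rectangle is flat for $\sigma$ in one direction and for $w$ in the other. Split these according to the direction and to the size of $a_\sigma(K)\sim a$. Then $a_w(K)\lesssim A/a$ by \eqref{eq:median}, and case (3) gives
\[
N_\sigma N_w\lesssim(aA)^{1/2}(A^2/a)^{1/2}=A^{3/2}.\qedhere
\]
\end{proof}

\section{Weighted estimates for commutators}\label{sec:comm}
The little BMO norm was defined in \eqref{eq:real}. It dominates the norm of the product BMO space of Chang and Fefferman \cite{CF}.

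\begin{thm}\label{thm:comm}
Let $T$ be as in Theorem \ref{thm:main} and $A=[w]_{A_2}$. Then
\begin{align*}
\|[b,T]\|_{L^2(w)\to L^2(w)}&\lesssim A^{9/4}\log^C(eA)\|b\|_{\bmo},\\
\|[H_1,[b,H_2]]\|_{L^2(w)\to L^2(w)}&\lesssim A^{5/2}\log^C(eA)\|b\|_{\BMO_{\rm prod}}.
\end{align*}
For arbitrarily large $A$ there are $w$ and $b$ with $\|b\|_{\bmo}\lesssim1$ such that both $[b,H_1H_2]$ and $[H_1,[b,H_2]]$ have norm $\gtrsim A^{9/4}$ on $L^2(w)$.
\end{thm}

\begin{proof}
For the first estimate we follow \cite{CPP}. The commutator is the derivative of $e^{zb}Te^{-zb}$ at $z=0$. If $|z|\le(CA\|b\|_{\bmo})^{-1}$, then \eqref{eq:RH}, H\"older's inequality and the John--Nirenberg inequality give $[w|e^{zb}|^2]_{A_2}\lesssim A$. Now use Cauchy's estimate and Theorem \ref{thm:main}.

For the second we follow \cite{FeSa}. Let $P_\epsilon$, $\epsilon\in\{\pm\}^2$, be the Fourier projections onto the quadrants. The bi-commutator is a linear combination of the operators $P_{-\epsilon}bP_\epsilon$, and each of these depends only on $P_{-\epsilon}b$. By \cite{CF} we may therefore replace $b$ in it by a bounded function of norm $\lesssim\|b\|_{\BMO_{\rm prod}}$. Apply Theorem \ref{thm:main} and \eqref{eq:A2} to both projections.

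For the lower bounds take $w,f,g$ from Section \ref{sec:lower} and $b=\tau$. Every pairing below is a finite sum of products of one-dimensional pairings as in \eqref{eq:limit}, so we may compute in the model. By \eqref{eq:norms}, it suffices to show that both commutators, tested on $f$ and $g$, have size $\gtrsim N^2n$. Since $\tau f_l=lf_l$ and $\tau g=Ng$, \eqref{eq:pairing} gives
$$
\Sigma:=\E\big[g\,[\tau,\calH_1\calH_2]f\big]=\sum_{l<N}(N-l)\E[g\,\calH_1\calH_2f_l]\gtrsim N^2n.
$$
When the bi-commutator acts on $f_l$ we may replace $\tau$ by $\tau-l$. This yields
$$
-\E\big[g\,[\calH_1,[\tau,\calH_2]]f\big]=\Sigma+\sum_{l<N}\E\big[(\tau-l)(\calH_2f_l\,\calH_1g+\calH_1f_l\,\calH_2g)\big].
$$
We show that the last sum is $O(Nn)$. By Lemma \ref{lem:G} we have
$$
\calH_1g=\sum_{j<N}p^{-j-1}1_{\{\tau\ge j\}}(\calH_11_G)^{(j)},\qquad(\tau-l)\calH_2f_l=\sum_{l'>l}1_{\{\tau\ge l'\}}(\calH_2\psi)^{(l)}.
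$$
In the product, the terms with $j\ne l$ have mean zero, because $\E\calH_11_G=\E1_G\calH_11_G=0$. The terms with $j=l$ form a geometric series in $l'$ with sum $\lesssim\|1_G\calH_2\psi\|_2$. This is $O(n)$, as $|\calH_2\pi|\le\sum_r\pi_{(r,n]}\le2\pi^*\le32n$ on $G$. The other product is symmetric.
\end{proof}

The sharp exponent in three or more parameters remains open.

\end{document}
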